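\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vep}{\varepsilon}
\newcommand{\tmin}{\tau_{\min}}
\newcommand{\tmax}{\tau_{\max}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Specification and large deviations for Sinai billiards]
{The specification property and full large deviations principles for Sinai billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

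\begin{abstract}
We prove that the flow of every planar Sinai billiard with finite horizon has the specification property, and hence the gluing orbit property. This answers a question of Bomfim and Varandas. We also prove that the Liouville measure satisfies a full level-2 large deviations principle, both for the collision map and for the flow. The rate function is the Lyapunov exponent minus the entropy, except on measures that charge an explicit class of grazing periodic orbits, where it is infinite. As a consequence, every continuous observable and the displacement of the periodic Lorentz gas satisfy a large deviations principle on their whole range, and not only near the mean. No genericity of the table and no condition on recurrence to the singularities is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Since Sinai proved their ergodicity in 1970 \cite{Si}, dispersing billiards have been the main test of whether the theory of uniformly hyperbolic systems survives in mechanical models. Much of it does. Exponential decay of correlations and the classical limit theorems hold in spite of the singularities caused by grazing collisions (see \cite{Y98,CM} and the survey \cite{DL}), and there is a unique measure of maximal entropy \cite{BD,CD}.

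Large deviations are less well understood. For a transitive volume preserving Anosov system, the work of Orey and Pelikan \cite{OP}, Young \cite{Y90} and Kifer \cite{Ki} gives a complete answer: the volume of the set of orbits that imitate an invariant measure $\nu$ up to time $n$ decays like $e^{-n(\lambda(\nu)-h(\nu))}$, where $\lambda$ is the sum of the positive Lyapunov exponents and $h$ is the entropy. For Sinai billiards, Rey-Bellet and Young \cite{RY}, Melbourne and Nicol \cite{MN} and Demers and Zhang \cite{DeZ} obtained \emph{local} large deviations principles. Their proofs perturb a transfer operator with a spectral gap, so they describe regular observables in a small neighborhood of the mean. To our knowledge the full principle has not been established for any Sinai billiard. Among systems with singularities, the closest result is that of Chung, Rivera-Letelier and Takahasi \cite{CRT} for smooth interval maps.

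The classical route to a full principle passes through Bowen's specification property. Bomfim and Varandas \cite{BV} showed that a weaker gluing orbit property is enough when the reference measure is weak Gibbs for a bounded potential with tempered variation. With large deviations in view, they asked whether Sinai billiard flows have this property \cite[Question 3(a)]{BV}.

Our first purpose is to answer this question: every planar Sinai billiard flow with finite horizon has specification (Theorem~\ref{thm:spec}). This may be unexpected, because unstable curves of the collision map are cut into arbitrarily short pieces. The flow, however, is continuous, and a tangency folds a wave front without tearing it. We therefore follow continua in place of curves, as in Kato's theory of continuum-wise expansive homeomorphisms \cite{Ka}. The result is an analogue of Blokh's theorem that continuous mixing interval maps have specification \cite{Bl}.

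Our second purpose is to solve the problem behind the question. We prove the full level-2 large deviations principle for every such table and identify the rate function (Theorems~\ref{thm:map} and~\ref{thm:flow}). This does not follow from specification and \cite{BV}, since the logarithm of the unstable Jacobian is unbounded and no weak Gibbs property is available. Nor does it follow from Pesin theory, which requires the logarithm of the distance to the singularities to be integrable (see \cite{LM}); this can fail even for measures of positive entropy \cite{CDLZ}. The difficulty is that an orbit may pass extremely close to scatterers that it does not hit, and this leaves no trace on its Lyapunov exponent. Our main observation is that \emph{two} typical orbits of an aperiodic measure of finite exponent, followed until they separate, enclose a large family of true orbits, however close they come to other scatterers.

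Section~\ref{sec:statements} contains the definitions and the main results. Examples are given in Section~\ref{sec:examples} and open questions in Section~\ref{sec:open}. In Section~\ref{sec:tools} we develop the tools common to all the proofs. Specification is proved in Section~\ref{sec:spec} and the large deviations principles in Section~\ref{sec:LDP}.

\section{Preliminaries and statement of the main results}\label{sec:statements}

\subsection{Preliminaries}

\subsubsection{Sinai billiards}
Consider a $\Z^2$-periodic family of pairwise disjoint compact convex subsets of $\R^2$, finite modulo $\Z^2$, whose boundaries are $C^3$ curves of positive curvature. These are the \emph{scatterers}, and the table $Q\subset\R^2/\Z^2$ is the complement of their interiors. The table has \emph{finite horizon} if every line meets the interior of a scatterer. In that case, by compactness, there are $\tmax,d_0>0$ such that every segment of length $\tmax$ has a point at depth at least $d_0$ in some scatterer. Let $\tmin>0$ be the least distance between two scatterers.

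The billiard flow $(\Phi_t)_t$ acts on the compact metrizable space $\Omega$ obtained from $Q\times S^1$ by identifying incoming and outgoing vectors at the boundary. A tangency does not change the velocity, so every point has exactly one trajectory. Limits of trajectories are trajectories, so the flow is continuous. It preserves the Liouville probability measure $\bar\mu$.

Let $M$ be the compact set of outgoing unit vectors at $\partial Q$, and let $\varphi\in[-\frac\pi2,\frac\pi2]$ be the angle with the normal. For $x\in M^\circ=\{\cos\varphi>0\}$, let $Tx$ be the next non-tangential collision and $\tau(x)\in[\tmin,\tmax]$ the time needed to reach it. Then $T$ is a Borel bijection of $M^\circ$. It preserves the probability measure $\mu$ with density proportional to $\cos\varphi$ with respect to arclength and $\varphi$. A flight or an orbit is \emph{regular} if it is tangent to no scatterer. Almost every orbit is regular, and on regular orbits $T$ is the usual collision map.

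\subsubsection{Specification and gluing orbit properties}
Fix a metric $d$ on $\Omega$; the choice does not matter. The flow has the \emph{specification property} if for every $\vep>0$ there is $t_*>0$ such that, for all points $x_1,\dots,x_k$ and intervals $[s_i,t_i]$ with $s_{i+1}-t_i\ge t_*$, some $x\in\Omega$ satisfies
$$
d(\Phi_tx,\Phi_tx_i)<\vep\qquad\text{for } t\in[s_i,t_i],\ 1\le i\le k .
$$
The \emph{gluing orbit property} of \cite{BV} asks only that any finitely many pieces of orbit can be shadowed in succession with some transition times bounded in terms of $\vep$. It follows from specification.

\subsubsection{Lyapunov exponents and pinched orbits}
Let $R$ be the radius of curvature of the boundary. The curvature $B>0$ of the unstable wave front just after a collision is given by Sinai's continued fraction, that is, by
$$
B\circ T=\frac{2}{(R\cos\varphi)\circ T}+\frac1{\tau+1/B}.
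$$
The positive Lyapunov exponent of a $T$-invariant probability measure $\nu$ on $M^\circ$ is
$$
\lambda(\nu)=\int\log(1+\tau B)\,d\nu\in(0,+\infty].
$$
We write $h(\nu)$ for its entropy, which is finite by Lemma~\ref{le:coding}. The invariant probability measures of the flow are the suspensions $\bar\nu$ of these measures. Their exponent $\lambda(\bar\nu)$ and entropy $h(\bar\nu)$ are those of $\nu$ divided by $\int\tau\,d\nu$.

\begin{definition}
Number the collisions of a $T$-orbit by the integers. If the flight after the $k$-th collision is tangent to a scatterer, the \emph{sign} of this tangency is $(-1)^k$ when the scatterer lies on the right and $(-1)^{k+1}$ when it lies on the left. A periodic orbit is \emph{pinched} if it has tangencies of both signs.
\end{definition}

The factor $(-1)^k$ is there because each reflection exchanges left and right.

\subsubsection{Large deviations}
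Random variables $Z_t$ with values in a compact metrizable space satisfy the \emph{large deviations principle} with rate function $I$ if $I$ is lower semicontinuous, takes values in $[0,+\infty]$, and
$$
\limsup_{t\to\infty}\frac1t\log \mathbb P(Z_t\in F)\le-\inf_F I,
\qquad
\liminf_{t\to\infty}\frac1t\log \mathbb P(Z_t\in U)\ge-\inf_U I
$$
for all closed sets $F$ and open sets $U$. Spaces of probability measures carry the weak$^*$ topology.

\subsection{Statement of the main results}
In the following statements $Q$ is any table with finite horizon.

\subsubsection{Specification}

\begin{maintheorem}\label{thm:spec}
The billiard flow has the specification property. In particular it has the gluing orbit property.
\end{maintheorem}

All orbits are allowed here, including grazing ones, and time is not reparametrized.

\subsubsection{Large deviations principles}

\begin{maintheorem}\label{thm:map}
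Under $\mu$, the empirical measures $\frac1n\sum_{k=0}^{n-1}\delta_{T^kx}$ satisfy the large deviations principle in the space of probability measures on $M$. The rate function is
$$
I(\nu)=\lambda(\nu)-h(\nu)
$$
if $\nu$ is a $T$-invariant measure on $M^\circ$ giving no mass to pinched periodic orbits, and $I(\nu)=+\infty$ otherwise.
\end{maintheorem}

\begin{maintheorem}\label{thm:flow}
Under $\bar\mu$, the empirical measures $\frac1t\int_0^t\delta_{\Phi_sx}\,ds$ satisfy the large deviations principle in the space of probability measures on $Q\times S^1$. The rate function is $\bar I(\bar\nu)=\lambda(\bar\nu)-h(\bar\nu)$ if $\bar\nu$ is invariant and gives no mass to pinched periodic orbits, and $\bar I(\bar\nu)=+\infty$ otherwise.
\end{maintheorem}

The contraction principle and Varadhan's lemma \cite[Theorems 4.2.1 and 4.3.1]{DZ} give the following consequence, and its counterpart for the map.

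\begin{maincorollary}\label{cor}
For every continuous $\psi:Q\times S^1\to\R^k$, the averages $\frac1t\int_0^t\psi\circ\Phi_s\,ds$ satisfy the large deviations principle under $\bar\mu$, with the convex rate function $z\mapsto\inf\{\bar I(\bar\nu):\int\psi\,d\bar\nu=z\}$. If $k=1$, then
$$
\lim_{t\to\infty}\frac1t\log\int e^{\int_0^t\psi\circ\Phi_s\,ds}\,d\bar\mu
=\max_{\bar\nu}\Big\{\int\psi\,d\bar\nu-\bar I(\bar\nu)\Big\}.
$$
\end{maincorollary}

\section{Some examples}\label{sec:examples}

\begin{example}
Let $q(t)\in\R^2$ be the position of a particle in a periodic Lorentz gas with finite horizon. Corollary~\ref{cor} applied to $\psi(q,v)=v$ gives the large deviations principle for $(q(t)-q(0))/t$. The exponential cost of travelling with any prescribed mean velocity is the least value of $\bar I$ among the measures with that mean velocity.
\end{example}

\begin{example}
In a table with finite horizon, a shortest segment between two scatterers carries an orbit of period two. Let $\nu$ be its invariant measure. If we add a small disk tangent to the segment, all the tangencies have the same sign, and $I(\nu)=\lambda(\nu)$. If we add a second disk on the other side, the orbit becomes pinched. Its exponent is unchanged, but now $I(\nu)=+\infty$. Thus the exception in Theorem~\ref{thm:map} does occur.
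\end{example}

\begin{example}\label{ex:corridor}
Suppose that an open strip in $\R^2$ meets no scatterer. An orbit that closely shadows the middle line of the strip for a time $t$ makes an angle $O(1/t)$ with it, so it keeps its velocity for a further time proportional to $t$. It cannot be glued in bounded time to an orbit with a transverse velocity. Hence tables with an open corridor never have the gluing orbit property.
\end{example}

\section{Some comments and open questions}\label{sec:open}

Theorem~\ref{thm:spec} and Example~\ref{ex:corridor} decide the gluing orbit property for all tables of our class, except those that have a line avoiding the interiors of the scatterers but no open corridor. Although gluing fails in the presence of corridors, a large deviations principle may still hold.

\smallskip
\noindent{\bf Question 1:} Does Theorem~\ref{thm:flow} extend to tables with infinite horizon?
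\smallskip

We use the dimension in two places: two continua that cross a square in different directions meet, and a planar trajectory has only two sides.

\smallskip
\noindent{\bf Question 2:} Do specification and the full large deviations principle hold for dispersing billiards in dimension at least three?
\smallskip

Corollary~\ref{cor} defines a pressure function on all continuous observables, but says nothing about its regularity.

\smallskip
\noindent{\bf Question 3:} Can this pressure fail to be differentiable along a line of smooth observables?

\section{Angular coordinates and hyperbolicity}\label{sec:tools}

From now on the horizon is finite. The letters $c$ and $C$ denote positive constants that depend only on the table, unless otherwise indicated.

\subsection{The orbit equation}
A collision with a given scatterer is determined by the angles $\theta^-,\theta^+$ of the incoming and outgoing velocities, lifted so that $0\le\theta^+-\theta^-\le2\pi$. Indeed, the outer normal has angle $\frac12(\theta^-+\theta^++\pi)$, and $\cos\varphi=\sin\frac12(\theta^+-\theta^-)$. These are $C^2$ coordinates on $M$, in which $\mu$ has density proportional to $R\cos\varphi$. Bialy and Mironov \cite{BM} used such coordinates for convex billiards. Their advantage here is that the equations of motion stay smooth at grazing collisions. We measure distances in the maximum norm. Time reversal exchanges $\theta^-$ and $\theta^+$ up to additive constants, so every statement below has a reversed form.

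A \emph{word} is a sequence $(O_1,\dots,O_n)$ of scatterers, modulo $\Z^2$, in which consecutive terms are distinct and at distance at most $\tmax$. Given a word and real numbers $\theta_0,\dots,\theta_n$, let $v_k=(\cos\theta_k,\sin\theta_k)$, let $q_k\in\partial O_k$ be the point whose normal has angle $\frac12(\theta_{k-1}+\theta_k+\pi)$, and put
$$
a_k=\tfrac12R(q_k)\sin\tfrac12(\theta_k-\theta_{k-1}),\qquad
\tau_k=v_k\cdot(q_{k+1}-q_k),\qquad
F_k=v_k\wedge(q_k-q_{k+1}).
$$
The sequence $(\theta_k)$ is a \emph{solution} if $F_k=0$ and $\tau_k>0$ for $0<k<n$. It is a \emph{path} if in addition $0\le\theta_k-\theta_{k-1}\le2\pi$ for all $k$. A path obeys the law of reflection, but may run through other scatterers. It is \emph{regular} if all $a_k>0$ and each segment $[q_k,q_{k+1}]$ meets only $O_k$ and $O_{k+1}$. A regular path is a piece of a true orbit. We call $\theta_0,\theta_n$ the \emph{end angles} and $\sum\tau_k$ the \emph{duration}.

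Differentiation gives $v_k\wedge dq_k=a_k(d\theta_{k-1}+d\theta_k)$ and $v_k\wedge dq_{k+1}=-a_{k+1}(d\theta_k+d\theta_{k+1})$. Hence
\begin{equation}\label{eq:dF}
dF_k=a_k\,d\theta_{k-1}+(a_k+\tau_k+a_{k+1})\,d\theta_k+a_{k+1}\,d\theta_{k+1},
\end{equation}
and the $k$-th line, at distance $t$ from $q_k$, moves to its left by
\begin{equation}\label{eq:xi}
\xi(t)=t\,d\theta_k+a_k(d\theta_{k-1}+d\theta_k).
\end{equation}
There is $\delta_0>0$ such that
\begin{equation}\label{eq:dom}
a_k+\tau_k+a_{k+1}\ge|a_k|+|a_{k+1}|+\tfrac12\tmin
\end{equation}
whenever $(\theta_{k-1},\theta_k,\theta_{k+1})$ is within $2\delta_0$ of three consecutive angles of a path through $O_k,O_{k+1}$. Put $\alpha=\max R/(\max R+\tmin)<1$.

\begin{lemma}\label{le:solve}
\begin{enumerate}
\item[(a)] Fix a path and $r\le\delta_0$. For any end angles within $r$ of its own, exactly one solution within $\delta_0$ of the path has these end angles. It is within $r$ of the path and is a $C^1$ function of the end angles.
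\item[(b)] The difference $\Delta$ of two solutions within $\delta_0$ of a path satisfies
$$|\Delta_k|\le\alpha^k|\Delta_0|+\alpha^{n-k}|\Delta_n|.$$
\item[(c)] If $|F_k(\theta)|\le s$ for all $k$ and \eqref{eq:dom} holds within $2s/\tmin$ of $\theta$, then some solution within $2s/\tmin$ of $\theta$ has the same end angles as $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $p>0$, the map $\theta\mapsto(\theta_k-pF_k(\theta))_{0<k<n}$ has Lipschitz constant $1-p\tmin/2$ on any cube where \eqref{eq:dom} holds. The contraction principle and the implicit function theorem give (a) and (c).

For (b), integrate \eqref{eq:dF} along the segment between the two solutions. Then $\Delta$ solves a linear three-term equation whose averaged coefficients satisfy \eqref{eq:dom}. For any solution of this linear equation, $|\Delta_{k-1}|\le|\Delta_k|$ implies $|\Delta_k|\le\alpha|\Delta_{k+1}|$, and symmetrically. Now write $\Delta$ as the sum of a solution vanishing at $0$ and one vanishing at $n$.
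\end{proof}

\subsection{Unstable curves}
An \emph{unstable curve} $V\subset M$ is a $C^1$ graph of $\theta^-$ over $\theta^+$ with slope at most $\alpha$ in absolute value. Its \emph{length} $|V|$ is that of its $\theta^+$-range. Suppose that a variation of a path has $d\theta_{k-1}=-b_k\,d\theta_k$ with $|b_k|\le\alpha$, and put $r_k=a_k(1-b_k)$. By \eqref{eq:dF},
\begin{equation}\label{eq:riccati}
b_{k+1}=\frac{a_{k+1}}{a_{k+1}+\tau_k+r_k}\in[0,\alpha],\qquad
r_{k+1}=b_{k+1}(\tau_k+r_k),\qquad
\frac{\partial r_{k+1}}{\partial r_k}=b_{k+1}^2 .
\end{equation}
So along regular flights $T$ maps unstable curves to unstable curves. It expands them by the factor $1/b_{k+1}\ge1/\alpha$, which is comparable to $1/\cos\varphi$ at the image. The \emph{expansion} of a path is $\prod_{k=2}^nb_k^{-1}$, computed from $b_1=0$. By \eqref{eq:riccati}, any other choice of $|b_1|\le\alpha$ changes it by a bounded factor.

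A \emph{front} is a curve $T^kV_0$, where $k\ge0$ and $V_0$ is a compact arc of $\{\theta^-=\text{const}\}$ whose next $k$ flights are regular. Fronts are unstable curves of bounded curvature in the sense of \cite[Chapter 4]{CM}. \emph{Reversed fronts} are their images under time reversal.

We use three classical facts about Sinai billiards. An \emph{$n$-cell} is the closure of the set of points whose next $n$ flights are regular and end on prescribed scatterers. These $n$ collisions extend continuously to the cell.

\begin{itemize}
\item[(F1)] \emph{Mixing} (\cite{Si}, \cite[Chapter 6]{CM}). The flow is mixing with respect to $\bar\mu$.
\item[(F2)] \emph{Linear complexity} (Bunimovich; see \cite[Lemma 5.2]{Ch}). There is $K$ such that, for each $n$, every set of sufficiently small diameter meets at most $Kn$ of the $n$-cells. Also, every sufficiently short unstable curve is, up to finitely many points, a union of at most $Kn$ arcs whose next $n$ flights are regular.
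\item[(F3)] \emph{Growth lemma} (\cite[Theorem 5.52]{CM}). For each $\delta>0$ there is $C_\delta$ such that the following holds for every front $V\subset\{\cos\varphi\ge\delta\}$, every $n\ge0$ and every $s>0$. The set of $x\in V$ for which $T^nx$ is within $s$ of an end of its smooth component of $T^nV$ has length at most $C_\delta s$.
\end{itemize}

The \emph{margin} $e(x)$ is the minimum of $\cos\varphi(x)$, $\cos\varphi(Tx)$ and the distances from the flight of $x$ to the scatterers other than the two at its ends. For a fixed word, the same expression is a uniformly Lipschitz function of the three angles involved. So a solution is a regular path if, along each flight, its angles differ from those of a regular path by less than $c$ times the margin.

\begin{lemma}\label{le:margin}
If all the flights from an unstable curve $V$ are regular and $V$ extends a length $s$ on both sides of $x$, then $e(x)\ge cs$.
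\end{lemma}

\begin{proof}
Along $V$ and $TV$ the difference $\theta^+-\theta^-$ changes monotonically, at rate at least $1-\alpha$. This bounds the two cosines. If the distance from a flight to a third scatterer is less than $\tmin/2$, it is attained at some $t\ge\tmin/2$ in the interior of the flight. By \eqref{eq:xi} it then changes along $V$ at rate at least $\tmin/2$. Since it does not vanish on $V$, it is at least $cs$ at $x$.
\end{proof}

\begin{lemma}\label{le:growth}
There is $0<\delta_1\le\min\{\frac12,\frac12\delta_0\}$ with the following property. For every unstable curve $V$ of length $\ell\le\delta_1$ there are a compact arc $V'$ in its middle half and an integer $1\le m\le C|\log\ell|$ such that $|T^mV'|=\delta_1$ and, for $z\in V'$,
$$
e(T^jz)\ge c\ell\quad(0\le j<m),\qquad \prod_{j=1}^m\cos\varphi(T^jz)\ge\ell^{C}.
$$
Moreover, some $z$ in the middle half of $V$ has $e(T^jz)\ge c\ell$ for all $j\ge0$.
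\end{lemma}

\begin{proof}
Fix $p$ with $\alpha^{-p}\ge6Kp$, and take $\delta_1$ small enough for (F2) with $n=p$. Let $W$ be an unstable curve of length $l\le\delta_1$. Take an arc $W_1\subset W$ of length at least $l/(Kp)$ whose next $p$ flights are regular, and let $W_2$ be its closed middle third. Then $l'=|T^pW_2|\ge2l$. By Lemma~\ref{le:margin} the $p$ flights from $W_2$ have margin at least $cl$.

Let $\sigma$ be the minimum of $\cos\varphi$ on $TW_2\cup\dots\cup T^pW_2$, attained at $y\in T^jW_2$. We claim that $l'\ge cl/\sigma$, and may assume that $\sigma$ is small. The part of $T^jW_1$ going from $y$ towards the nearby boundary of $M$ has length at most $C\sigma$, and $\cos\varphi\le\sigma$ on it. Its preimage therefore has length at most $C\sigma^2$. This preimage contains an image of a third of $W_1$, so $\sigma^2\ge cl$. If $|T^jW_2|\ge\sigma$, the claim follows. Otherwise $\cos\varphi\le2\sigma$ on $T^jW_2$, so the $j$-th step expands by at least $c/\sigma$, and the claim follows again. Hence the product of the $p$ cosines is at least $(cl/l')^p\ge(l/l')^C$.

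Start with the middle half of $V$, repeat this construction until the length reaches $\delta_1$, and trim the last curve. The length at least doubles each time. The bounds on the cosines telescope, because the lengths of unstable curves are bounded. This proves the first assertion. Applying it again to $T^mV'$, and so on, gives nested compact arcs and hence the point $z$.
\end{proof}

\subsection{Boxes and bridges}

\begin{definition}
Fix a path with $n$ collisions and $\rho\le\delta_0$. Consider the solutions given by Lemma~\ref{le:solve}(a) whose end angles are within $\rho$ of its own. If they are all regular paths, they form a \emph{box} of radius $\rho$, and the given path is its \emph{center}. The first collisions of these paths form the \emph{entrance} of the box and the last collisions its \emph{exit}. A continuum in the entrance \emph{crosses} the box if $\theta_n$ takes both of its extreme values on it.
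\end{definition}

The paths of a box with the central value of $\theta_0$ end on a front of length $2\rho$, the \emph{exit curve}. Those with the central value of $\theta_n$ start on a reversed front of length $2\rho$, the \emph{entrance curve}. By Lemma~\ref{le:solve}(b), the exit is within $\alpha^{n-1}\rho$ of the exit curve in the $\theta^-$-direction, and symmetrically for the entrance. By the same lemma, the durations of the paths differ by at most $C\rho$. An arc of a front that crosses the box is mapped onto a front of length $2\rho$.

We use two standard facts from topology. A continuous real function on a continuum maps some subcontinuum onto any given compact subinterval of its range. Two continua in a square, joining the two different pairs of opposite sides, intersect. Put $\eta=(1-\alpha)/8$.

\begin{lemma}\label{le:cross}
Let $D$ be the coordinate square of radius $r$ about $x\in M$. Consider a box of radius $\rho$ with $n$ collisions and $\alpha^{n-1}\rho\le\eta r$. Suppose that its entrance curve passes within $\eta r$ of $x$ and extends over the $\theta^-$-range of $D$. Then a continuum $U$ contains a continuum crossing the box in either of the following cases:
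\begin{enumerate}
\item[(a)] $U\subset D$ and $U$ joins the two sides of $D$ on which $\theta^+$ is constant;
\item[(b)] $U\cup\{x\}$ lies within $\eta r$ of an unstable curve, and the $\theta^+$-range of $U$ contains that of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $\theta_0$, the angle $\theta_1$ is strictly monotone in $\theta_n$. So the entrance is the region between two graphs over $\theta^-$. Over the $\theta^-$-range of $D$ it satisfies $|\theta^+-\theta^+(x)|\le(\alpha+3\eta)r<r$. Extend $\theta_n$ to a continuous function on $D$ that is strictly monotone in $\theta^+$. The first topological fact then gives (a). In case (b), take a subcontinuum with the same $\theta^+$-range as $D$. On it $|\theta^--\theta^-(x)|\le(\alpha+4\eta)r<r$, so (a) applies.
\end{proof}

\begin{lemma}[Bridges]\label{le:bridge}
Let $\delta,\vep>0$. For every sufficiently small $r\in(0,\delta/10)$ there is $t_0$ with the following property. For every front $V$ and reversed front $S$ of length $\delta$, and every $t\ge t_0$, there is a box of radius $r$ whose center starts within $\eta r$ of the middle third of $V$, ends within $\eta r$ of the middle third of $S$, and has duration within $\vep$ of $t$. Its number $n$ of collisions satisfies $\alpha^{n-1}\le\eta$, and $\cos\varphi\ge r\alpha^n$ at all the collisions of its paths.
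\end{lemma}

\begin{proof}
The middle third $V^\circ$ of $V$ lies in $\{\cos\varphi\ge c\delta\}$. Suppose that the smooth component of $T^{k+1}V^\circ$ extends a length $s$ on both sides of $T^{k+1}x$. Then its preimage extends at least $cs^2$ on both sides of $T^kx$, and $e(T^kx)\ge cs^2$ by Lemma~\ref{le:margin}. So (F3) gives
$$
|\{x\in V^\circ:e(T^kx)<s\}|\le C_\delta\sqrt s .
$$
Fix a large constant $C_1$ and let
$$
A^+=\{x: e(T^kx)\ge C_1r\alpha^k\ \ \forall k\ge0\},\qquad
A^-=\{x: e(T^{-k}x)\ge C_1r\alpha^k\ \ \forall k\ge1\}.
$$
Summing over $k$, we see that $A^+\cap V^\circ$ has positive length when $r$ is small in terms of $\delta$. The same holds for the neighboring fronts obtained by varying the constant value of $\theta^-$ on $V_0$. By Fubini's theorem, $A^+$ has positive $\mu$-measure in every neighborhood of $V^\circ$. Likewise $A^-$ has positive measure in every neighborhood of the middle third of $S$.

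Choose finitely many fronts and reversed fronts whose middle thirds approximate all the others within $\eta r/2$ in the Hausdorff distance. Intersect their $\eta r/2$-neighborhoods with $A^\pm$, thicken these sets slightly in the flow direction, and apply (F1). For all $t\ge t_0$ we obtain a regular path from $A^+$ to $A^-$ with the required ends and duration. Its $k$-th flight has margin at least $C_1r\max\{\alpha^k,\alpha^{n-k}\}$. If $C_1$ is large, Lemma~\ref{le:solve}(b) shows that moving the end angles by at most $r$ preserves half of these margins. Finally, increase $t_0$ so that $\alpha^{n-1}\le\eta$.
\end{proof}

\section{The specification property}\label{sec:spec}

\subsection{Unstable continua}
There is $c_0>0$ such that every trajectory has a collision with $\cos\varphi\ge c_0$ in each time interval of length $\tmax$. Otherwise it would stay within $d_0/2$ of a segment of that length, which is impossible. Fix any trajectory, regular or not, and let $y_j$, $j\in\Z$, be these collisions. Near $y_j$ the set $M$ is a cross-section of the continuous flow. So the flow defines a homeomorphism $H_j$ from a neighborhood of $y_j$, of uniform size, to a neighborhood of $y_{j+1}$. These maps are equicontinuous. The number of collisions on the way may vary from point to point.

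A \emph{$\delta$-chain} is a sequence of continua $C_j\ni y_j$ with $H_jC_j=C_{j+1}$ and diameters $D_j\le\delta$. Consider a stretch of at most $2N$ steps of such a chain. It involves at most $CN$ collisions. So if $\delta$ is small in terms of $N$, then (F2) covers the chain over this stretch by at most $K_N=C'N$ closed \emph{classes}, where $C'$ depends only on the table. In each class the trajectories are paths with a common word, and their angles are within $\delta_0$ of each other. Lemma~\ref{le:solve}(b) applies within a class. By connectedness, \emph{the oscillation of a continuous function on $C_j$ is at most the sum of its oscillations on the classes}.

\begin{lemma}\label{le:chain}
If $N$ is large and $\delta$ is small in terms of $N$, every trajectory has a $\delta$-chain $(C_j)_{j\le0}$ such that $D_j\le2^{-\lfloor|j|/N\rfloor}\delta$ for all $j$, and $D_{j_*}=\delta$ for some $-N<j_*\le0$.
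\end{lemma}

\begin{proof}
For large $n$, let $C_{-n}$ be an arc of $\{\theta^-=\text{const}\}$ starting at $y_{-n}$. Increase its length from zero until $\max_{-n\le j\le0}D_j=\delta$. For $-n+N\le j\le-N$, Lemma~\ref{le:solve}(b) and the remark above give
$$
D_j\le K_N\alpha^N(D_{j-N}+D_{j+N})\le\tfrac12\max\{D_{j-N},D_{j+N}\}.
$$
For $j<-n+N$, use the stretch from $-n$ to $j+N$. The initial angle is constant on it, so $D_j\le\frac12D_{j+N}$. By induction $D_j\le2^{-\lfloor|j|/N\rfloor}\delta$, and the maximum is attained in $(-N,0]$. Now let $n\to\infty$ and take Hausdorff limits along a subsequence.
\end{proof}

The continuum $C_{j_*}$ may be folded many times. Nevertheless part of it is almost straight.

\begin{lemma}\label{le:thin}
Let $\eta_0>0$. If $N$ is large in terms of $\eta_0$ and $\delta$ is small in terms of $N$, then there are a straight unstable curve $V$ of length $\ell=\delta/(6K_N^3)$ and a continuum $U\subset C_{j_*}$ that lies within $\eta_0\ell$ of $V$ and has the same $\theta^+$-range.
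\end{lemma}

\begin{proof}
Use the classes of the stretch from $j_*-N$ to $j_*$. For two paths of one class, with $n>N$ collisions, the proof of Lemma~\ref{le:solve}(b) gives $|\Delta_{n-1}+\hat b\Delta_n|\le\alpha^N\delta$. Here $|\hat b|\le\alpha$, and $\hat b$ is determined by the averaged coefficients. These coefficients vary by $O(\delta)$ over the class, so $\hat b$ varies by at most $\alpha^N$ when $\delta$ is small. Hence $C_{j_*}$ is covered by at most $K_N$ strips. Each strip consists of the points within $w=2\alpha^N\delta$, in the $\theta^-$-direction, of a line of slope at most $\alpha$ in absolute value.

If the $\theta^+$-range of $C_{j_*}$ has length $l$, then $\delta\le K_N(l+2w)$. So $l\ge\delta/(2K_N)$ for large $N$, and this range contains $3K_N^2$ consecutive closed intervals of length $\ell$. Say that two strips are \emph{linked} over an interval if they intersect over it. Two strips whose slopes differ by at least $\eta_0/(4K_N)$ intersect over a range of length at most $16K_Nw/\eta_0$, which is less than $\ell$ for large $N$. They are therefore linked over at most two of our intervals. So there is an interval $J$ over which no such pair is linked.

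Take a subcontinuum $U\subset C_{j_*}$ with $\theta^+$-range $J$. Any two strips meeting $U$ are joined by a sequence of strips linked over $J$. Hence $U$ is within
$$
K_N\Big(2w+\frac{\eta_0\ell}{4K_N}\Big)+w\le\eta_0\ell
$$
of one of the lines. The last inequality holds for large $N$ because $K_N^4\alpha^N\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spec}}
We first glue the past of one trajectory to the future of another. Here trajectories are regarded as curves in $Q$ parametrized by time.

\begin{proposition}\label{prop:glue}
There is $c>0$ such that for every $\vep>0$ there is $t_*$ with the following property. For all trajectories $q^-,q^+$ and all $t\ge t_*$, some trajectory $q$ satisfies
$$
\dist(q(s),q^-(s))\le\vep e^{cs}\quad(s\le0),\qquad
\dist(q(s),q^+(s))\le\vep\quad(s\ge t).
$$
\end{proposition}

\begin{proof}
By Lemma~\ref{le:growth} there is $c_1\in(0,\frac14)$ with this property: every unstable curve of length $\ell\le\delta_1$ has a point $z$ in its middle half such that each initial piece of the orbit of $z$ is the center of a box of radius $c_1\ell$. Fix $N$ as in Lemmas~\ref{le:chain} and~\ref{le:thin} with $\eta_0=\eta c_1$. It depends only on the table. Let $\delta$ be small in terms of $\vep$.

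Number the collisions $y_j$ of $q^-$ so that $y_{-N}$ is the first one after time $0$. Take the chain of Lemma~\ref{le:chain}, and let $s^-\in[0,C]$ be the time of $y_{j_*}$. In a class of the step from $C_j$ to $C_{j+1}$, the collision points vary by at most $C(D_j+D_{j+1})$. So do the duration of the step and the position at any given time during the step. Summing over the classes gives the same bounds on $C_j$. Since $D_j$ decays exponentially, every trajectory $q$ through $C_{j_*}$ can be shifted in time so that
\begin{equation}\label{eq:asym}
\dist(q(s),q^-(s))\le C\delta e^{cs}\qquad(s\le0),
\end{equation}
and it then meets $C_{j_*}$ at a time within $C\delta$ of $s^-$. Reversing time, we obtain a continuum $C^+$ with the symmetric property for $q^+$ on $[t,\infty)$, associated with a time $s^+\in[t-C,t]$.

Let $U,V,\ell$ be given by Lemma~\ref{le:thin}, let $z\in V$ be as above, and put $\rho=c_1\ell$. Take $r$ and $t_0$ from Lemma~\ref{le:bridge} for curves of length $2\rho$ and precision $\delta$. Fix $n$ with $\alpha^{n-1}\rho\le\eta r$. By Lemma~\ref{le:cross}(b), a subcontinuum of $U$ crosses the box of radius $\rho$ centered on the first $n$ collisions of $z$. Its image $U^-$ at the exit is within $\eta r$ of the exit curve $V^-$ and has the same $\theta^+$-range. In the same way, a subcontinuum of $C^+$ is carried backwards through a box to a continuum $U^+$, which is within $\eta r$ of a reversed front $S^+$ of length $2\rho$ and has the same $\theta^-$-range. The centers of these two boxes have durations $t^\pm\le n\tmax$.

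If $t$ exceeds a bound depending only on $\delta$, then $s^+-s^--t^--t^+\ge t_0$. Take a bridge from $V^-$ to $S^+$ with this duration, up to an error $\delta$. By Lemma~\ref{le:cross}(b), $U^-$ contains a continuum crossing the bridge, and $U^+$ contains one crossing it in reversed time. In the square of end angles of the bridge, these continua join different pairs of opposite sides. So they intersect.

We obtain a trajectory from $C_{j_*}$ to $C^+$ whose duration is within $C\delta$ of $s^+-s^-$. Shift it in time so that \eqref{eq:asym} holds. It then meets $C^+$ within time $C\delta$ of $s^+$, and so stays within $C\delta$ of $q^+$ on $[t,\infty)$. It remains to take $C\delta\le\vep$.
\end{proof}

The rest is Bowen's induction \cite{Bo}. Let trajectories $q_1,\dots,q_k$ and intervals $[s_i,t_i]$ with gaps at least $t_*$ be given. We may assume that $e^{-ct_*}\le\frac12$. Put $q^{(1)}=q_1$, and let $q^{(i+1)}$ be obtained from Proposition~\ref{prop:glue} by gluing $q^{(i)}$ on $(-\infty,t_i]$ to $q_{i+1}$ on $[s_{i+1},\infty)$. On $[s_i,t_i]$, the trajectory $q^{(k)}$ is within $\vep+\vep\sum_{j\ge0}2^{-j}=3\vep$ of $q_i$.

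Finally, the maximal distance between the positions of two trajectories during $[-1,1]$ is a continuous metric on $\Omega$, so it defines the topology. Enlarging each interval by $1$ on both sides gives specification for this metric. \qed

\section{From boxes to large deviations}\label{sec:LDP}

\subsection{Reduction to a subshift}
A \emph{marked trajectory} is a bi-infinite path, modulo $\Z^2$, that enters the interior of no scatterer. In other words, it is a billiard trajectory in which some of the tangencies are recorded as collisions. Marked trajectories form a compact set in the product topology. The \emph{itinerary} of one of them is the sequence of pairs $(O_k,O_{k+1})$ modulo $\Z^2$, which belong to a finite alphabet.

\begin{lemma}\label{le:coding}
A marked trajectory is determined by its itinerary. A finite regular path is determined by its word and by the velocities $v_0$ and $v_n$.
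\end{lemma}

\begin{proof}
Take two paths with the same word, and let $P_k^-=\Delta v_{k-1}\cdot\Delta q_k$ and $P_k^+=\Delta v_k\cdot\Delta q_k$. The vector $v_k-v_{k-1}$ is $2\cos\varphi_k$ times the outer normal. So strict convexity gives $P_k^+\ge P_k^-$, with strict inequality if $\Delta q_k\ne0$ and $\cos\varphi_k>0$. Also
$$
P_{k+1}^--P_k^+=\tfrac12(\tau_k+\tilde\tau_k)|\Delta v_k|^2,
$$
where $\tau_k,\tilde\tau_k$ are the two flight times. In the finite case $P_1^-=P_n^+=0$, so all the increments vanish and the paths agree.

In the infinite case the $P_k^\pm$ are bounded. Hence $\Delta v_k\to0$, and so $P_k^\pm\to0$, as $k\to\pm\infty$. Again all the increments vanish. The two trajectories thus share their velocities and their non-tangential collisions, and so they coincide.
\end{proof}

Marked trajectories therefore form a subshift $(\widehat\Sigma,\sigma)$, on which the collisions and the flight times are continuous functions. Let $\Sigma\subset\widehat\Sigma$ be the closure of the set of regular orbits. We regard $\mu$ as a measure on $\Sigma$.

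The recursion \eqref{eq:riccati} for $r_k$ is a contraction. Run from $-\infty$, it defines continuous functions $r_k$ on $\widehat\Sigma$, with $r_0=1/B$ on $T$-orbits. Put
$$
\chi=-\log b_1=\log\frac{\tau_0+r_0}{r_1}:\ \widehat\Sigma\to(0,+\infty].
$$
This function is continuous, and it differs from $-\log\cos\varphi_1$ by a bounded function. The expansion of a finite piece of a marked trajectory is, up to a bounded factor, the exponential of the corresponding Birkhoff sum of $\chi$.

For a $\sigma$-invariant probability measure $\nu$ let $\lambda(\nu)=\int\chi\,d\nu$. If $\lambda(\nu)<\infty$, then almost surely no tangency is recorded. So the continuous map $\pi:\widehat\Sigma\to M$ given by the zeroth collision identifies these measures with the $T$-invariant measures of finite exponent. It preserves exponent and entropy.

Define $I(\nu)=\lambda(\nu)-h(\nu)$ for $\sigma$-invariant $\nu$ giving no mass to pinched periodic orbits, and $I(\nu)=+\infty$ for all other probability measures on $\widehat\Sigma$. Theorem~\ref{thm:map} follows, by the contraction principle, from the next statement.

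\begin{theorem}\label{thm:shift}
Under $\mu$, the measures $E_n(\omega)=\frac1n\sum_{k<n}\delta_{\sigma^k\omega}$ satisfy the large deviations principle with rate function $I$.
\end{theorem}

\subsection{The orbits enclosed by two trajectories}\label{sub:two}
Fix $\vep>0$ with $\alpha e^{20\vep}<1$, and $\gamma>0$. A marked trajectory $x$ is \emph{tempered} if
$$
\cos\varphi_k\ge\gamma e^{-\vep|k|}\qquad\text{for all }k\in\Z .
$$
Nothing is required of its distance to the scatterers that it misses.

Consider the angles $\theta_{-m},\dots,\theta_n$ of a tempered $x$, where $m,n\ge1$. We call $[-m,n]$ a \emph{window}. Parametrize the nearby solutions by
$$
u=(-1)^n\Delta\theta_n,\qquad s=(-1)^{m+1}\Delta\theta_{-m},
$$
and let $\mathcal R$ be the rectangle $|u|\le\kappa e^{-4\vep n}$, $|s|\le\kappa e^{-4\vep m}$. Here $\kappa$ is small in terms of $\vep$ and $\gamma$, and does not depend on the window.

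By Lemma~\ref{le:solve}(b), $|\Delta\theta_k|\le2\kappa e^{-4\vep|k|}$ on $\mathcal R$. So these solutions are paths with $a_k>0$, and $\sum_k|\Delta\log a_k|\le C\kappa/(\gamma\vep)$. Compute $b_k$ and $r_k$ from $b_{-m+1}=0$. By \eqref{eq:riccati}, $\sum_k|\Delta r_k|\le C\sum_k|\Delta\theta_k|$, and therefore
\begin{equation}\label{eq:dist}
\sum_{k>-m+1}|\Delta\log b_k|\le C\kappa/(\gamma\vep).
\end{equation}
In particular, the expansion of every path of $\mathcal R$ is at most twice that of $x$.

An \emph{obstacle} is a pair consisting of a flight $[q_k,q_{k+1}]$ of $x$ in the window and a third scatterer at distance less than $\tmin/4$ from it. All other third scatterers are missed by every path of $\mathcal R$. For an obstacle, let $G:\mathcal R\to\R$ be the signed distance from the $k$-th line to the scatterer, positive when the line misses it. A path of $\mathcal R$ is regular exactly when $G>0$ for every obstacle, and pieces of marked trajectories have $G\ge0$.

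Define the sign $\varsigma=\pm1$ of an obstacle as for a tangency. By \eqref{eq:xi} and its reversed form,
\begin{equation}\label{eq:dG}
dG=\varsigma\,(X\,du+Y\,ds),\qquad X=(t+r_k)\prod_{j=k+1}^nb_j>0,\quad Y>0.
\end{equation}
Here $t\in[\frac12\tmin,\tau_k-\frac12\tmin]$ is the place of closest approach, and $Y$ is given by the same formula as $X$ in reversed time. We need two properties of these coefficients.

\begin{itemize}
\item[(i)] On $\mathcal R$, the coefficients $X$ and $Y$ differ from their values at $x$ by factors in $[1-\kappa',1+\kappa']$, where $\kappa'\to0$ as $\kappa\to0$.
\item[(ii)] Along $x$, the ratio $X/Y$ grows by a factor at least $1+c$ from one obstacle to the next.
\end{itemize}

Property (i) follows from \eqref{eq:dist}. For (ii), regard $X$ as a function of time along $x$. It is continuous at collisions by \eqref{eq:riccati}, and its logarithmic derivative is $1/(t+r_k)\ge c$. Symmetrically, $Y$ decreases. Two obstacles are at least $\tmin/2$ apart in time, which gives (ii).

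\begin{lemma}\label{le:two}
Suppose that a piece of a marked trajectory $y$ corresponds to a point $(u_1,s_1)\in\mathcal R$ with $u_1s_1\neq0$. If $\kappa$ is small, then $\mathcal R$ contains a box of radius $c\min\{|u_1|,|s_1|\}$.
\end{lemma}

\begin{proof}
For each obstacle, evaluate $X$ and $Y$ at $x$ and put
$$
Z=X|u_1|+Y|s_1|,\qquad D=\frac{Xu_1+Ys_1}{Z}.
$$
If $u_1s_1>0$, then $|D|=1$. If $u_1s_1<0$, then $|D|=|\varrho-1|/(\varrho+1)$ with $\varrho=X|u_1|/(Y|s_1|)$. So by (ii) there is $\beta\in(0,1)$, depending only on the table, such that at most one obstacle has $|D|<\beta$. Let $\varsigma_*$ be its sign, or $1$ if there is none. Consider the points
$$
z=\Big(\frac{u_1}2+h_1|u_1|,\ \frac{s_1}2+h_2|s_1|\Big)\in\mathcal R,
\qquad \varsigma_*h_1,\ \varsigma_*h_2\in\Big[\frac\beta8,\frac\beta4\Big].
$$
Integrating \eqref{eq:dG} from $x$ to $z$ and from $y$ to $z$, and using (i), we get
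\begin{align*}
G(z)&\ge G(x)+\tfrac12\varsigma DZ+\varsigma(X|u_1|h_1+Y|s_1|h_2)-\kappa'Z,\\
G(z)&\ge G(y)-\tfrac12\varsigma DZ+\varsigma(X|u_1|h_1+Y|s_1|h_2)-\kappa'Z .
\end{align*}
Both $G(x)$ and $G(y)$ are nonnegative, so we may use whichever inequality contains $+\frac12|D|Z$. This gives $G(z)\ge(\frac\beta8-\kappa')Z$ for the exceptional obstacle and $G(z)\ge(\frac\beta4-\kappa')Z$ for the others. Thus all these paths are regular once $\kappa'<\beta/8$.
\end{proof}

\begin{lemma}\label{le:periodic}
Let $x$ be a periodic orbit of $T$. If $x$ is pinched, then $x\notin\Sigma$. If it is not pinched and $\kappa$ is small, then for every window the rectangle $\mathcal R$ contains a box of radius $\frac14\kappa e^{-4\vep(m+n)}$.
\end{lemma}

\begin{proof}
The orbit is tempered for small $\gamma$. Suppose that all its tangencies have the same sign $\varsigma$. By \eqref{eq:dG}, the corresponding functions $G$ are positive on the quadrant $\varsigma u>0$, $\varsigma s>0$. For the other obstacles, $G(x)$ is bounded away from zero by periodicity, so $G>0$ on $\mathcal R$ for small $\kappa$. The quadrant contains the required box.

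If $x$ is pinched, then both signs recur periodically. Fix a window containing three tangencies with signs $+,-,+$ in this order. If $x$ were in $\Sigma$, some $(u,s)\in\mathcal R$ would be a regular path. By \eqref{eq:dG}, the numbers $\bar X_iu+\bar Y_is$, $i=1,2,3$, would have signs $+,-,+$. Here the bars denote averages over the segment from $(0,0)$ to $(u,s)$. This is impossible, because $\bar X_i/\bar Y_i$ increases with $i$, by (i) and (ii).
\end{proof}

The next result replaces the approximation of hyperbolic measures by horseshoes.

\begin{proposition}\label{prop:boxes}
Let $\nu$ be an ergodic measure on $\widehat\Sigma$ with $I(\nu)<\infty$. Fix $\zeta>0$ and finitely many cylinders. For arbitrarily large $L$ there are at least $e^{(h(\nu)-\zeta)L}$ boxes of radius $\delta_1/2$, with distinct words of length $L$, such that:
\begin{enumerate}
\item[(a)] all their paths have expansion at most $e^{(\lambda(\nu)+\zeta)L}$;
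\item[(b)] in each word, the frequency of each given cylinder is within $\zeta$ of its $\nu$-measure.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\vep$ much smaller than $\zeta$, and write $L=m+n$ for a window $[-m,n]$.

\smallskip\noindent\emph{Step 1: typical trajectories.}
Since $\log\cos\varphi$ is integrable, there are $\gamma>0$ and a set $\Gamma$ of positive measure consisting of tempered trajectories. Reducing $\Gamma$, we may assume the following for all $x\in\Gamma$ and all windows with $L\ge L_0$. The averages of $\chi$ and of the indicators of the given cylinders over the window are within $\vep$ of their integrals, and the word of $x$ in the window has $\nu$-measure at most $e^{-(h(\nu)-\vep)L}$.

The first condition comes from Birkhoff's theorem in both directions of time. The second is a two-sided form of the Shannon--McMillan--Breiman theorem. To see it, let $i_j$ be the infimum, over $l\ge j$, of the information of the zeroth letter given the next $l$ letters. Then $\int i_j\,d\nu\to h(\nu)$. The information of a word is at least the Birkhoff sum of $i_j$ over all but its last $j$ places, so Birkhoff's theorem applies again.

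\smallskip\noindent\emph{Step 2: boxes of radius $e^{-9\vep L}$.}
We claim that almost every $x\in\Gamma$ has infinitely many windows for which $\mathcal R$ contains a box of radius $e^{-9\vep L}$. If $\nu$ is periodic, this follows from Lemma~\ref{le:periodic}. Otherwise, by Poincar\'e recurrence, the distributions of the future and of the past of the itinerary have no atoms. So almost every $x\in\Gamma$ is a limit of points $y\in\Gamma$ whose future and past both differ from those of $x$.

Take such a $y$ close to $x$, and put $\rho_k=\kappa^3e^{-8\vep|k|}$. Suppose that $k\ge0$, that $x$ and $y$ have the same $k$-th scatterer, and that $|\Delta\theta_j|\le\rho_j$ for $j=k-1,k$. Their outgoing rays are then $C\rho_k$-close. Each ray, when prolonged, enters its next scatterer to a depth at least $c\gamma^2e^{-2\vep k}$, which is much larger than $\rho_k$. So the other ray enters that scatterer too, at a point within $C\sqrt{\rho_k}$. Neither trajectory runs through a scatterer, so their flight times differ by at most $C\sqrt{\rho_k}$. Consequently they have the same $(k+1)$-th scatterer, and $|\Delta\theta_{k+1}|\le C\sqrt{\rho_k}$.

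The futures differ, so there is a first $n\ge0$ with $|\Delta\theta_n|>\rho_n$. The scatterers agree up to time $n$, and for small $\kappa$
$$
\kappa^3e^{-8\vep n}<|\Delta\theta_n|\le\kappa e^{-4\vep n}.
$$
Define $m$ in the same way in the past. Then $y$ gives a point of $\mathcal R$, and Lemma~\ref{le:two} yields a box of radius $c\kappa^3e^{-8\vep L}$. Both $m$ and $n$ tend to infinity as $y\to x$. This proves the claim.

Let $\Gamma_{m,n}$ be the union of the cylinders, on the window $[-m,n]$, of those $x\in\Gamma$ for which this window has such a box. By the claim and the Borel--Cantelli lemma, $\sum\nu(\Gamma_{m,n})=\infty$. As $\sum(m+n)^{-3}<\infty$, infinitely many windows have $\nu(\Gamma_{m,n})\ge L^{-3}$. By Step 1, each of them provides at least $L^{-3}e^{(h(\nu)-\vep)L}$ distinct words carrying a box of radius $\rho=e^{-9\vep L}$. By \eqref{eq:dist}, the expansion on these boxes is at most $Ce^{(\lambda(\nu)+\vep)L}$.

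\smallskip\noindent\emph{Step 3: enlarging the boxes.}
Take one of these boxes, with word $w$. Apply Lemma~\ref{le:growth} to its exit curve and, in reversed time, to its entrance curve. This gives extensions $ww^+$ and $w^-w$ by at most $C\vep L$ collisions each, and two intervals of length $\delta_1$ of final and of initial angles.

Choose one angle in each interval. They determine a regular path with word $ww^+$ and one with word $w^-w$. In the middle of $w$, both are within $C\alpha^{L/2}$ of the center of the box. Splice them there and apply Lemma~\ref{le:solve}(c). We get a solution for $w^-ww^+$ with the chosen end angles, within $C\alpha^{L/2}$ of the spliced sequence. Since $\alpha e^{20\vep}<1$, this error is $o(\rho)$.

The arcs given by Lemma~\ref{le:growth} lie in the middle halves of the exit and entrance curves. So the part of our solution along $w$ belongs to the original box. Along $w^\pm$ the margins were at least $c\rho$, so the solution is regular there too, and its cosines have changed by at most a factor $2$. We have thus built a box of radius $\delta_1/2$ for $w^-ww^+$. By Lemma~\ref{le:growth}, its expansion is at most $e^{(\lambda(\nu)+C\vep)L}$.

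Finally, keep only the words for which the lengths of $w^-$ and $w^+$ take their most frequent pair of values. This divides their number by at most $L^2$. The extended words are then distinct and of a common length at most $(1+C\vep)L$. For small $\vep$ they satisfy the proposition.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:shift} and~\ref{thm:map}}

\subsubsection{Upper bound}
This part follows the scheme of \cite{Y90,Ki}. Let $[w]$ be a cylinder of $\Sigma$ that fixes the collisions $0,\dots,n$. By Lemma~\ref{le:coding}, the last velocity is injective on the regular points of $[w]$ in any curve $\{\theta^-=\text{const}\}$. Changing variables to this velocity and integrating over the curves gives
$$
\mu([w])\le C\sup_{[w]}e^{-S_n\chi},
$$
where $S_n$ denotes the Birkhoff sum. Let $f$ be continuous on $\Sigma$ and let $\chi_j=\min\{\chi,j\}$. The variational principle for the continuous potential $f-\chi_j$ gives
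$$
\limsup_{n\to\infty}\frac1n\log\int e^{S_nf}d\mu\le
\max_\nu\Big\{h(\nu)+\int(f-\chi_j)\,d\nu\Big\},
$$
where $\nu$ runs over the invariant measures on $\Sigma$.

Let $I_\Sigma=\lambda-h$ on these measures and $I_\Sigma=+\infty$ on all others. The functions in braces are upper semicontinuous on a compact set and decrease with $j$. So the right side tends to $\max_\nu\{\int f\,d\nu-I_\Sigma(\nu)\}$ as $j\to\infty$. The function $I_\Sigma$ is convex and lower semicontinuous, so it is the Legendre transform of this maximum. Chebyshev's inequality and compactness now give the upper bound with rate $I_\Sigma$ on closed sets \cite[Theorem 4.5.3]{DZ}. By Lemma~\ref{le:periodic}, $I\le I_\Sigma$.

\subsubsection{Lower bound}
Let $I(\nu)<\infty$, and consider a neighborhood of $\nu$ defined by finitely many cylinders. By the ergodic decomposition, the values of $\nu$ on these cylinders and the number $I(\nu)$ can be approximated simultaneously by those of a finite convex combination of ergodic components. So we may assume that $\nu=\sum p_i\nu_i$ with $\nu_i$ ergodic and $I(\nu_i)<\infty$.

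Apply Lemma~\ref{le:bridge} with $\delta=\delta_1$, $\vep=1$ and $t=t_0$. The resulting bridges have a fixed radius $r$, at most $n_0$ collisions and bounded expansion. Given $\zeta>0$, take for each $i$ the boxes of Proposition~\ref{prop:boxes} for $\nu_i$, with a large length $L_i\ge n_0/\zeta$.

Let $V$ be any front of length $\delta_1$, and fix $i$. For each box of the $i$-th family, take a bridge from $V$ to its entrance curve. By Lemma~\ref{le:cross}(b), an arc of $V$ crosses the bridge. By Lemma~\ref{le:cross}(a), applied at the end of the center of the bridge, the image of a smaller arc crosses the box. The image of this arc at the exit of the box is again a front of length $\delta_1$. Keep the boxes whose bridges have the most frequent number of collisions. Their arcs follow different words at the same time, so they are disjoint.

Thus $V$ contains at least $n_0^{-1}e^{(h(\nu_i)-\zeta)L_i}$ disjoint arcs with the following properties. Each follows a word of the $i$-th family after at most $n_0$ collisions, and is then mapped onto a front of length $\delta_1$, with expansion at most $Ce^{(\lambda(\nu_i)+\zeta)L_i}$.

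Iterate this construction until the lengths of the words add up to at least $n$. Choose the indices so that the $i$-th family accounts for a proportion of the total length tending to $p_i$. On all the final arcs, the frequencies of the given cylinders up to time $n$ are within $O(\zeta)+o(1)$ of their $\nu$-measures. Each of these arcs has length at least $\delta_1$ divided by the product of the expansion bounds. So their total length is at least
$$
\exp\Big(-n\Big[\sum_ip_iI(\nu_i)+O(\zeta)+o(1)\Big]\Big).
$$
Now let $V$ run over the arcs $\{\theta^-=\text{const}\}$ of a square on which the density of $\mu$ is bounded below, and integrate. Since $\sum p_iI(\nu_i)=I(\nu)$, letting $\zeta\to0$ gives the lower bound with rate $I$.

Comparing the two bounds on small neighborhoods of a measure gives $I_\Sigma\le I$. So $I=I_\Sigma$ is lower semicontinuous. It is nonnegative by the lower bound. \qed

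\subsection{Proof of Theorem~\ref{thm:flow}}
For a probability measure $\nu$ on $\Sigma$ put $\tau(\nu)=\int\tau_0\,d\nu$ and
$$
\Psi(\nu)=\frac1{\tau(\nu)}\int\!\!\int_0^{\tau_0}\delta_{(q_0+sv_0,\,v_0)}\,ds\,d\nu .
$$
Both maps are continuous, and $\bar I(\bar\nu)=\inf\{I(\nu)/\tau(\nu):\Psi(\nu)=\bar\nu\}$. Hence $\bar I$ is lower semicontinuous.

Write a $\bar\mu$-random point as $\Phi_s\pi(\omega)$ with $0\le s<\tau_0(\omega)$. The law of $\omega$ has density bounded above and below with respect to $\mu$. The empirical measure of this point at time $t$ differs from $\Psi(E_n(\omega))$, in total variation, by at most
$$
C\,\frac{1+|n\,\tau(E_n(\omega))-t|}{t}.
$$

For the lower bound at $\Psi(\nu)$, take $n=\lfloor t/\tau(\nu)\rfloor$ and apply Theorem~\ref{thm:shift} to a small neighborhood of $\nu$.

For the upper bound on a closed set $F$, let $F'$ be a closed neighborhood of $F$. Cover $\Psi^{-1}(F')$ by finitely many closed subsets $F_j$ on which $\tau(\cdot)$ varies by at most $\vep$. Let $n$ be the number of collisions up to time $t$; it takes $O(t)$ values, all comparable to $t$. If $t$ is large and the empirical measure of the flow lies in $F$, then $E_n\in F_j$ for some $j$, and $n\ge(t-C)/\max_{F_j}\tau$. By Theorem~\ref{thm:shift}, the exponential rate of this event is at most
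$$
-\min_j\frac{\inf_{F_j}I}{\max_{F_j}\tau}\le-\frac{\tmin}{\tmin+\vep}\,\inf_{F'}\bar I .
$$
Letting $\vep\to0$ and shrinking $F'$ to $F$ completes the proof. \qed

\end{document}
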